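\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\PP}{{\bf P}^2}
\newcommand{\KK}{\mathbb K}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{{\cal O}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cN}{{\cal N}}
\newcommand{\mm}{{\bf m}}
\newcommand{\ee}{{\bf e}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}
\title{The postulation of uniform fat points with respect to stable bundles on the plane.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the conditions imposed by $n$ general points of multiplicity $m$ on the sections of a vector bundle on $\PP$, in characteristic zero. For any bundle which is stable on a smooth cubic, for instance any exceptional bundle, we prove maximal rank in all twists once $n$ exceeds a bound independent of $m$. For general stable bundles of discriminant at least $13$, a single bound serves for all ranks and Chern classes. We give applications to base loci on the Hilbert scheme and to resolutions of fat point ideals.
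\end{abstract}

\section{Introduction}\label{intro}

The subject of this paper is the postulation of fat points in $\PP$ with respect to vector bundles. We work over an algebraically closed field $K$ of characteristic $0$. Given general points $P_1,\ldots,P_n$ and an integer $m\ge1$, let $Z=mP_1+\cdots+mP_n$ be the {\it uniform\/} fat point scheme defined by $I(Z)=\bigcap I(P_i)^m$. Its length is $l(Z)=nm(m+1)/2$. We say that $Z$ {\it postulates well\/} with respect to a vector bundle $V$ if the restriction map
$$\rho_k(V,Z):H^0(V(k))\to H^0(V(k)|_Z)$$
has maximal rank for every $k$.

For $V=\cO_{\PP}$ this is a question about the Hilbert function of $Z$, and the SHGH Conjecture predicts good postulation when $n\ge9$. This has been proved for $m\le42$ (\cite{Du}), for $n$ a square (\cite{E}), and for $n$ large in terms of $m$ (\cite{AH}). Its asymptotic consequence, Nagata's conjecture, was recently proved in \cite{O}; see \cite{T}, \cite{B} and \cite{It} for expositions and extensions.

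For the cotangent bundle $\Omega$ it is a question about the generators of $I(Z)$. Following an idea of Hirschowitz, Gimigliano, Harbourne and Id\`a \cite{GHI} use $\rho_{k+1}(\Omega,Z)$ to study the multiplication map $I(Z)_k\otimes H^0(\cO_{\PP}(1))\to I(Z)_{k+1}$. The Uniform Resolution Conjecture (\cite{Ha}) says that this map has maximal rank for $n\geq 9$. In \cite{GHI} it is deduced from the SHGH Conjecture and two further conjectures.

The bundles $\cO_{\PP}$ and $\Omega$ are the first two of the infinitely many exceptional bundles, and the same question makes sense for every stable bundle. This is the higher rank interpolation problem, which governs the base loci of divisors on the Hilbert scheme of points (\cite{ABCH}, \cite{CH}). Comparing $V$ with sums of line bundles does not solve it, since this leaves an uncertainty of the order of $\sqrt{l(Z)}$ conditions for each unit of rank.

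We prove two theorems on this problem, both valid for a fixed number of points and unbounded multiplicity.

\smallskip
(a) If $V$ is stable on some smooth cubic, then $Z$ postulates well with respect to $V$ for {\it all\/} $m$, as soon as $n$ exceeds a bound depending only on $V$ (Theorem \ref{thmA}). This applies to every exceptional bundle.

(b) There is an absolute constant $n_0$ such that, for $n\ge n_0$ and all $m$, $Z$ postulates well with respect to a general stable bundle of {\it any\/} rank $r\geq 2$ and any Chern classes with discriminant $\Delta\ge13$. The condition on $\Delta$ can be dropped if $r$ is prime to $3c_1$ and $nm^2\ge n_0r^4$ (Theorem \ref{thmB}).

\smallskip\noindent
It follows that $Z$ lies outside the stable base locus of the divisor classes $\mu H-\frac12B$ on the Hilbert scheme, except possibly for $\mu$ within $O(1/\sqrt{l(Z)})$ of the edge of the effective cone (Corollary \ref{hilb}). The cases $V=\cO_{\PP}$ and $V=\Omega$ of (a) give the Hilbert function and the resolution of $I(Z)$ for $n\ge n_0$ and all $m$ (Corollary \ref{urc}).

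The main idea is to degenerate $H^0(V(k))$ to a direct sum of $r$ spaces of monomials {\it whose dimensions differ by at most one}. Exact balance is essential, because $Z$ imposes the same number of conditions on each summand. We achieve it in Section \ref{split}. On a Tate curve the components of a stable bundle are linked in a cycle, and by rescaling them we can pass monomials from each component to the next, one at a time. Sections \ref{triangles} and \ref{collide} prove maximal rank for the summands, and in fact for every linear system of roughly the same shape.

Several tools are borrowed. The degeneration to the normal cone of a cubic, followed by a degeneration of theta functions and a count along the columns of a sheared triangle, is the method of \cite{O}. The asymptotic counterpart of our Proposition \ref{almost} is contained in \cite[Proposition 8.1]{It}. Cutting diagrams of monomials is due to Dumnicki \cite{Du}. Collisions of four fat points were studied in \cite{CM2} and \cite{E}, and transversality by means of Wronskians is used in \cite{CM1}.

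In rank greater than one, earlier results are as follows. The Uniform Resolution Conjecture was proved for $m\le3$ (\cite{GM}, \cite{Id}, \cite{GI}), and for $n$ an even square and $m$ not too small (\cite{HHF} with \cite{E}). The interpolation problem was solved for general simple points in \cite{Hu} and for monomial schemes in \cite{CH}.

Our results do not reach small $n$. The constants are effective but large, so the conjectures above are not settled here for all $n\ge10$. We also do not treat unequal multiplicities, and general bundles with $\Delta<13$ are covered only under the extra hypotheses in (b).

\section{Preliminaries}\label{prelims}

We begin with some notation and standard facts. Write $\xi_+=\max(\xi,0)$, and let $\{\xi\}$ be the fractional part of $\xi$. For a sheaf $V$ of rank $r$ on $\PP$, the slope is $\mu(V)=c_1/r$. The discriminant $\Delta$ is defined by
$$\chi(V)=r\,(P(\mu)-\Delta),\qquad P(\mu)=(\mu+1)(\mu+2)/2.$$
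A stable bundle is {\it exceptional\/} if ${\rm Ext}^1(V,V)=0$. It is then the only point of its moduli space, so it counts as a general stable bundle.

\begin{remark}\label{facts}
Fix integers $r\ge2$, $c_1$ and $\chi$. We will use the following results.
\begin{itemize}
\item[(i)] If $\Delta>1$, there are stable vector bundles with these invariants (\cite{DLP}).
\item[(ii)] The torsion free slope-semistable sheaves with these invariants form an irreducible stack, if there are any (\cite{HL}).
\item[(iii)] Each twist of a general stable bundle has at most one nonzero cohomology group (\cite{GH}).
\end{itemize}
\end{remark}

\begin{lem}\label{restrict}
Let $C$ be a smooth cubic and $V$ a general stable bundle. Then $V|_C$ is semistable, and it is stable if $\gcd(r,3c_1)=1$. The latter condition holds if $V$ is exceptional.
\end{lem}

\begin{proof}
Let ${\cal A}$ be the bundle of traceless endomorphisms of $V$. Since $H^2({\cal A}(-3))=H^0({\cal A})^*=0$, the map $H^1({\cal A})\to H^1({\cal A}|_C)$ is onto. Deformations of $V$ are unobstructed, so they induce a complete family of deformations of $V|_C$ with fixed determinant. The general member of such a family on an elliptic curve is semistable, hence stable if the rank $r$ is prime to the degree $3c_1$. If $V$ is exceptional, then $h^0({\cal A}|_C)=h^1({\cal A}|_C)=0$, and a simple bundle on an elliptic curve has coprime rank and degree (\cite{A}).
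\end{proof}

Let $W$ be a finite dimensional space of sections of a vector bundle on a smooth irreducible surface, and let $\mm$ be a list of multiplicities. We denote by $\rk(W;\mm)$ the rank of the restriction of $W$ to general fat points with these multiplicities. It is at least the rank at any particular distinct points, and it does not change under field extension. We call $W$ {\it injective\/} or {\it surjective for\/} $\mm$ if this restriction map is so. The list consisting of $N$ copies of $M$ is written $M^N$.

Let $\KK=K((t^{\mathbb R}))$ be the field of Hahn series, with valuation $v$. It is complete and algebraically closed, with residue field $K$ and value group $\mathbb R$.

\begin{lem}\label{degen}
Each of the following operations preserves $\dim W$ and does not increase $\rk(W;\mm)$.
\begin{itemize}
\item[(a)] For $W\subset K[x^{\pm1},y^{\pm1}]^r$, give integer weights to $x$, $y$ and the basis vectors $\ee_1,\ldots,\ee_r$, and replace $W$ by the span of the leading forms of its elements.
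\item[(b)] For a smooth irreducible curve $C$ on the surface, let $W_l$ be the space of leading coefficients along $C$ of the elements of $W$ vanishing to order at least $l$ on $C$. Replace $W$ by $\gr_CW=\bigoplus y^lW_l$, a space of sections on the normal bundle of $C$, with fibre coordinate $y$.
\item[(c)] For a space $W$ over $\KK$ of $r$-tuples of polynomials in $y$ whose coefficients are Laurent series converging for $v(z)=0$, replace $W$ by its reduction $\overline W\subset K[z^{\pm1},y]^r$. This is the space of residues of those elements all of whose coefficients have $v\ge0$.
\end{itemize}
\end{lem}

\begin{proof}
In (a) the new space is a limit of translates of $W$ under a torus action, and the translates all have the same rank. In (b) it is the limit of $W$ in the deformation to the normal cone of $C$. So both follow by semicontinuity.

In (c), Gaussian elimination on coefficients of least valuation gives a basis of $W$ reducing to a basis of $\overline W$. Lift general points of $(K^*)^2$ to $\KK$. The matrix of jets of the first basis then reduces to that of the second.
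\end{proof}

A space $W=\bigoplus y^jW_j$ with $W_j\subset K[x^{\pm1}]$ will be called {\it graded}, with {\it rows\/} $W_j$. For a finite $S\subset\ZZ^2$, let $\langle S\rangle$ be the span of the $x^iy^j$ with $(i,j)\in S$. We also set $D(c_0,c_1,\ldots)=\bigoplus_{j\geq 0} y^jK[x]_{<c_j}$. The ranks of $\langle S\rangle$ are unchanged by translating $S$ or applying an element of $GL_2(\ZZ)$.

\begin{lem}\label{moves}
\begin{itemize}
\item[(a)] If $W$ is graded with $\dim W_j=c_j$, $j\ge0$, then $\rk(W;\mm)\ge\rk(D(c_0,c_1,\ldots);\mm)$. The same holds with the $c_j$ rearranged in decreasing order.
\item[(b)] If $S_1$ and $S_2$ are separated by a line, then
$$\rk(\langle S_1\cup S_2\rangle;\mm_1,\mm_2)\ge\rk(\langle S_1\rangle;\mm_1)+\rk(\langle S_2\rangle;\mm_2).$$
\item[(c)] The elements of $D(c_0,c_1,\ldots)$ having multiplicity at least $M$ at $N$ given points of the line $y=0$ form a graded space with rows of dimension $(c_j-N(M-j)_+)_+$.
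\end{itemize}
\end{lem}

\begin{proof}
(a) The Wronskian of each $W_j$ is nonzero, so at a general $x_0$ its vanishing orders are $0,\ldots,c_j-1$. Apply Lemma \ref{degen}(b) to the line $x=x_0$. Repeating the argument with $x$ and $y$ exchanged sorts the rows.

(b) Let $\lambda$ be an integral affine function, positive on $S_1$ and negative on $S_2$. Move the second group of points by a one-parameter subgroup of the torus, so that the jets there of the monomial $s$ are multiplied by $\tau^{\lambda(s)}$. In the matrix of jets, divide the column of each $s\in S_2$ by $\tau^{\lambda(s)}$. As $\tau\to0$ the matrix becomes block diagonal.

(c) If the points are the roots of $g(x)$, the condition is that $g^{(M-j)_+}$ divides the coefficient of $y^j$.
\end{proof}

\section{A balanced splitting on the normal bundle of a cubic}\label{split}

In this section $C$ is a Tate curve over $\KK$, that is, an elliptic curve whose $j$-invariant has negative valuation. Then $C=\KK^*/q^{\ZZ}$ analytically, and we scale $v$ so that $v(q)=1$. Let $z$ be the coordinate on $\KK^*$.

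The sections of a line bundle of degree $e$ on $C$ are the analytic functions with $f(qz)=\alpha z^{-e}f(z)$, where $\alpha\in\KK^*$ is determined by the bundle modulo $q^{\ZZ}$ (see \cite{FvP}). In higher rank we use cyclic systems
$$f_i(qz)=\alpha_i\,z^{-e_{i+1}}f_{i+1}(z),\qquad i\in\ZZ/r. \eqno(*)$$

\begin{lem}\label{theta}
Let $\Theta$ be the space of analytic solutions $\sum f_i\ee_i$ of $(*)$ on $\KK^*$, and put $\varphi_i=v(\alpha_i)$.
\begin{itemize}
\item[(a)] Every monomial $z^a\ee_i$ occurring in $\overline\Theta$ satisfies $\varphi_i\le a\le\varphi_{i-1}+e_i$.
\item[(b)] Assume $\varphi_i<\varphi_{i-1}+e_i$ for all $i$. Then $\overline\Theta$ has a basis consisting of the monomials $z^a\ee_i$ with $\varphi_i<a<\varphi_{i-1}+e_i$ and, for each $i$ with $\varphi_i\in\ZZ$, of one binomial
$z^{\varphi_i}\ee_i+\gamma_i\,z^{\varphi_i+e_{i+1}}\ee_{i+1}$ with $\gamma_i\in K^*$.
\end{itemize}
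\end{lem}

\begin{proof}
Write $f_i=\sum f_{i,a}z^a$. Then $(*)$ reads $q^af_{i,a}=\alpha_if_{i+1,a+e_{i+1}}$. So the indices fall into chains $(i,a)\mapsto(i+1,a+e_{i+1})$, and the step leaving $(i,a)$ changes the valuation of the coefficient by $a-\varphi_i$. At a coefficient of least valuation, the outgoing change is $\ge0$ and the incoming one is $\le0$. This gives (a).

Under the assumption of (b), the successive changes along a chain increase strictly from $-\infty$ to $+\infty$. Hence each chain carries a convergent solution, unique up to a scalar, and these solutions are a basis of $\Theta$. The least valuation on a chain is attained once, unless some change is $0$, in which case it is attained at the two ends of that step.
\end{proof}

\begin{remark}\label{cyclic}
The system $(*)$ defines a bundle of rank $r$ and degree $e=\sum e_i$ on $C$. Since $f_1$ determines the other $f_i$, this bundle is the direct image of a line bundle of degree $e$ under the isogeny $\KK^*/q^{r\ZZ}\to C$. It is therefore stable if $\gcd(r,e)=1$ (\cite{Od}). Its determinant has multiplier $\pm\alpha_1\cdots\alpha_rz^{-e}$.

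A stable bundle on $C$ has coprime rank and degree, and it is determined by its rank and determinant (\cite{A}). So every stable bundle of rank $r$ and degree $e$ is given by $(*)$, with {\it any\/} prescribed integers $e_i$ of sum $e$, and with $\alpha_1=\cdots=\alpha_{r-1}=1$ and $0\le v(\alpha_r)<1$.
\end{remark}

\begin{prop}\label{balance}
Let $\cE$ be a stable bundle on $C$ of rank $r$ and degree $e\ge r$, let $\cN$ be a line bundle of degree $9$, and let $J\ge1$. On the total space of $\cN$ consider a space of sections of the pullback of $\cE\otimes\cN^J$ of the form
$$W=\bigoplus_{l\ge0}y^lW_l,\qquad W_l\subset H^0(\cE\otimes\cN^{J-l}),$$
with equality for $l<J$. Put $u=\sum_{l\ge J}\dim W_l$, and assume that $u=0$ or $J\ge r(u+1)$. Then there are spaces of monomials $W^1,\ldots,W^r$ such that:
\begin{itemize}
\item[(i)] $\sum\dim W^i=\dim W$, and the numbers $\dim W^i$ differ by at most $1$;
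\item[(ii)] $\rk(W;\mm)\ge\sum\rk(W^i;\mm)$ for every $\mm$;
\item[(iii)] $9(J-l)_+\le\dim W^i_l\le9(J-l)_++e/r+2$, and $W^i_l=0$ whenever $W_l=0$.
\end{itemize}
\end{prop}

\begin{proof}
Rescale $z$ so that $\cN$ has multiplier $z^{-9}$. Put
$$d_i=\lfloor ie/r\rfloor-\lfloor(i-1)e/r\rfloor\ge1,\qquad 1\le i\le r,$$
and present $\cE$ as in Remark \ref{cyclic} with exponents $d_i$. Then $\cE\otimes\cN^j$ is given by $(*)$ with the same $\alpha_i$ and with $e_i=d_i+9j$. Jets can be computed in these analytic coordinates, so by Lemma \ref{degen}(c) we may replace $W$ by $\overline W$.

Choose integers $T_1,\ldots,T_{r-1}$ in $[0,J]$, to be specified below, and set $T_0=T_r=0$. Give $z^ay^l\ee_i$ the weight $a+w_i$, where
$$w_i-w_{i+1}=d_{i+1}+9T_i+5\qquad(1\le i<r),$$
and pass to the forms of highest weight as in Lemma \ref{degen}(a). We examine the result row by row.

Let $l=J-j$ with $1\le j\le J$. By Lemma \ref{theta}(b), a basis of $\overline W_l$ consists of:
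\begin{itemize}
\item the monomials $z^a\ee_i$ with $0<a<d_i+9j$;
\item for $1\le i<r$, a binomial $\ee_i+\gamma_iz^{d_{i+1}+9j}\ee_{i+1}$;
\item the monomial $z^{d_1+9j}\ee_1$, with a multiple of $\ee_r$ added to it if $v(\alpha_r)=0$.
\end{itemize}
The leading form of the last element is always $z^{d_1+9j}\ee_1$. That of the $i$-th binomial is its first term if $j\le T_i$ and its second term if $j>T_i$. So the limit is spanned by monomials. In this row the $i$-th component receives $d_i+9j-1$ of them, one more if $j\le T_i$, and one more if $j>T_{i-1}$.

Now let $l\ge J$. By Lemma \ref{theta}(a), only monomials $z^a\ee_i$ with $0\le a\le d_i$ occur in $\overline W_l$. Since $w_i-w_{i+1}>d_{i+1}$, our weights order these monomials first by component and then by exponent. Hence the limit is again spanned by monomials, and {\it it does not depend on the\/} $T_i$. Let $u_i$ be the total number of monomials that the $i$-th component receives from the rows $l\ge J$, so that $\sum u_i=u$.

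The whole limit is thus of the form $\bigoplus W^i\ee_i$. It satisfies (ii) and (iii), and
$$\dim W^i=\tfrac92J(J+1)+Jd_i+u_i+T_i-T_{i-1}.$$
We obtain (i) by taking
$$T_i=\left\lfloor\frac{i(Je+u)}r\right\rfloor-J\left\lfloor\frac{ie}r\right\rfloor-(u_1+\cdots+u_i),$$
provided that these numbers lie in $[0,J]$. If $u=0$, then $T_i=\lfloor J\{ie/r\}\rfloor$ and this is clear. In general $|T_i-J\{ie/r\}|\le u+1$. Since $\gcd(r,e)=1$, we have $1/r\le\{ie/r\}\le1-1/r$ for $0<i<r$, so $J\ge r(u+1)$ suffices.
\end{proof}

\begin{example}
Let $\cE$ be the restriction to a cubic of the exceptional bundle of slope $3/5$. Then $r=5$, $e=9$ and $(d_i)=(1,2,2,2,2)$. Take $J=10$ and $u=0$. With all $T_i=0$ the summands have dimensions $505,515,515,515,515$, and no scheme of length $513$ can have maximal rank on their sum. The choice $(T_1,\ldots,T_4)=(8,6,4,2)$ gives five summands of dimension $513$.
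\end{example}

\section{Postulation for triangles of monomials}\label{triangles}

The spaces $W^i$ are close to the following ones.

\begin{defn}
For real $a,h>0$, let $T(a,h)$ be the span of the $x^iy^j$ with $i,j\ge0$ and $i<a(h-j)$. Exchanging $x$ and $y$ turns $T(a,h)$ into $T(1/a,ah)$, and this leaves the quantity $ah^2$ unchanged.
\end{defn}

For $N$ points of multiplicity $M$, one expects the change from injectivity to surjectivity near $ah^2=N(M+\frac12)^2$. We will need to locate it with an error in $M$ smaller than $\frac12$.

\begin{prop}\label{almost}
There is an absolute constant $N_0$ such that the following holds for $2\le a\le12$, $N\ge N_0$ and $M\ge1$. The space $T(a,h)$ is surjective for $M^N$ if $ah^2\ge N(M+\frac34)^2$, and injective for $M^N$ if $ah^2\le N(M+\frac14)^2$.
\end{prop}

\begin{proof}
We may assume equality in each case. Put $b=4a$, $H=h/2$ and $\theta=\sqrt{bN}$.

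{\it Step 1: passing to a sheared triangle.} Let $C$ be a Tate curve with origin $O$ and affine equation $F=y^2+xy-x^3-a_4x-a_6$. If $x$ and $y$ have weights $1$ and $a$, then $F$ has weight $2a$. Hence $T(a,h)\otimes\KK$ has a basis of products $x^iy^\epsilon F^l$ with $\epsilon\in\{0,1\}$ and $i<a(h-2l-\epsilon)$. Let $A_l$ be the $l$-th row of $\gr_CT(a,h)$. Since $x^iy^\epsilon$ has a pole of order $2i+3\epsilon$ at $O$,
$$H^0\big(\cO_C(\lfloor b(H-l)-2a\rfloor O)\big)\subset A_l\subset H^0\big(\cO_C(\lfloor b(H-l)\rfloor O)\big).$$

Choose $0<\lambda<1$ with $\lambda b\equiv\theta \pmod{\ZZ}$, and $\beta\in\KK$ with $v(\beta)=\lambda$. Uniformize $C$ so that $O$ corresponds to $z=\beta^{-1}$. The function
$$\vartheta=\sum_{k\in\ZZ}(-1)^kq^{k(k-1)/2}(\beta z)^k$$
has simple zeros exactly over $O$, and its reduction is $1$. The elements of $H^0(\cO_C(eO))$ are the quotients $f/\vartheta^e$ with $f(qz)=(-\beta z)^{-e}f(z)$. By Lemma \ref{theta} with $r=1$, the reduction of this space contains the $z^i$ with $-\lambda e<i<(1-\lambda)e$, and it lies in the span of those with $-\lambda e\le i\le(1-\lambda)e$.

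Now apply the integral shear $(i,l)\mapsto(i+(\theta-\lambda b)l,\,l)$. As $b>2a+1$, the reduction of $\gr_CT(a,h)$ becomes a space lying between $\langle S(H-1)\rangle$ and $\langle S(H)\rangle$, where
$$S(G)=\{(i,l)\in\ZZ^2:\ l\ge0,\ \ 0\le i-\theta l+\lambda bG\le b(G-l)\}.$$
By Lemma \ref{degen}, it is enough to prove that $\langle S(H-1)\rangle$ is surjective in the first case and that $\langle S(H)\rangle$ is injective in the second.

{\it Step 2: counting columns.} Let $c_j$ be the number of columns of $S(G)$ with more than $j$ points. Applying Lemma \ref{moves}(a) to the columns and then to the rows, we may replace $\langle S(G)\rangle$ by $D(c_0,c_1,\ldots)$.

Each integer $i$ determines one $l$ for which $\xi=i-\theta l+\lambda bG$ lies in $[0,\theta)$. For $N$ large we have $\theta>b$. So the column over $i$, if nonempty, is an interval with top point $(i,l)$. It has more than $j$ points exactly when $p=l-j\ge0$ and $\xi\le X-bp$, where $X=bG-\theta j$.

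The values of $p$ with $X-bp\ge\theta$ give adjacent intervals of length $\theta$ for $i$. At most $\theta/b+1$ further values give intervals of length $X-bp$. So $c_j$ differs by at most $\theta/b+2$ from
$$\sum_{p\ge0}\min(\theta,(X-bp)_+).$$
The summand is monotone in $p$, so this sum differs by at most $\theta$ from the corresponding integral. Put $\kappa=bG/\theta$, so that $X/\theta=\kappa-j$, and recall that $\theta^2/b=N$. We find that $c_j=0$ for $j>\kappa$, and that, with an error of at most $2\theta$,
$$c_j\approx N(\kappa-j-\tfrac12)\ \ \hbox{ if }\kappa-j\ge1,\qquad
c_j\approx\tfrac12N(\kappa-j)^2\ \ \hbox{ if }0\le\kappa-j\le1.$$
Note that $bH/\theta=h\sqrt{a/N}$ and $\theta\le\sqrt{48N}$.

{\it Step 3: surjectivity.} Here $G=H-1$ and $\kappa=M+\frac34-b/\theta$. For $N$ large and $j<M$ we get
$$c_j\ge N(M-j)+N/4-3\theta\ge N(M-j).$$
By Lemma \ref{moves}(c), $N$ points on $y=0$ impose independent conditions.

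{\it Step 4: injectivity.} Here $G=H$ and $\kappa=M+\frac14$. Put $N'=\lfloor N/8\rfloor$. For $N$ large we have $c_j\le N(M-j)-N'$ for $j<M$, $c_M\le N/32+2\theta\le N'$, and $c_j=0$ for $j>M$.

Place $N-N'$ of the points on $y=0$. The kernel is graded, with rows of dimension at most
$$N'(M-1),\ N'(M-2),\ \ldots,\ N',\ 0,\ N'.$$
Sorting the rows by Lemma \ref{moves}(a) gives a subspace of $D(N'M,N'(M-1),\ldots,N')$. By Lemma \ref{moves}(c) this is injective for the remaining $N'$ points.
\end{proof}

\section{Letting the points collide}\label{collide}

Proposition \ref{almost} leaves a gap around the critical value of $ah^2$. We now close it by letting most of the points collide in groups of four.

In linear coordinates $\xi,\eta$ centred at a point, the ideal $(\xi^2-\tau^2,\eta^2-\tau^2)^m$ defines four points of multiplicity $m$. Its flat limit as $\tau\to0$ is $(\xi^2,\eta^2)^m$, since this ideal is contained in the limit and has the right colength $2m(m+1)$. A function lies in the limit exactly when it has multiplicity at least $2m$ and its term of degree $2m$ belongs to $\langle\xi^2,\eta^2\rangle^m$. This is a subspace of codimension $m$ in the space $B_{2m}$ of binary forms of degree $2m$, and we are free to move it by choosing $\xi$ and $\eta$.

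The next lemma is a variant of Rado's theorem on independent transversals.

\begin{lem}\label{rado}
Let $\phi_1,\ldots,\phi_k:U\to B_{2m}$ be linear maps, and let $\psi(I)$ be the rank of $(\phi_i)_{i\in I}$. For general coordinates $\xi_i,\eta_i$, the induced map $U\to\bigoplus_iB_{2m}/\langle\xi_i^2,\eta_i^2\rangle^m$ has rank at least
$$\min_{I\subset\{1,\ldots,k\}}\big(\psi(I)+m(k-|I|)\big).$$
\end{lem}

\begin{proof}
First, any subspace $A\subset B_{2m}$ maps with maximal rank to $B_{2m}/\langle\xi^2,\eta^2\rangle^m$ for general $\xi,\eta$. Indeed, the pencil $\langle\xi^2,\eta^2\rangle$ specializes to $\langle\xi^2,\xi\eta\rangle$, whose $m$-th power consists of the multiples of $\xi^m$. The vanishing orders of $A$ at a general point of the line are $0,\ldots,\dim A-1$, so the claim follows by semicontinuity.

We now use induction on $k$. Choose the first $k-1$ pairs so that the lemma holds for both $U$ and $\ker\phi_k$, and let $U_1\subset U$ be the subspace they cut out. By the claim, a general last pair either imposes $m$ conditions on $U_1$ or cuts out $U_1\cap\ker\phi_k$. In the first case the bound for $U$ gives the result, with $k\notin I$. In the second case the bound for $\ker\phi_k$ gives it, with $k\in I$.
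\end{proof}

\begin{thm}\label{scalar}
There is an absolute constant $c_0$ with the following property. Let $R\ge1$, $n\ge c_0R^2$ and $m\ge1$, and define $h>0$ by $9h^2=nm(m+1)$. Let $W=\bigoplus_{j\ge0}y^jW_j$ be a graded space with
$$\lceil9(h-R-j)\rceil_+\le\dim W_j\le\lceil9(h+R-j)\rceil_+\qquad\hbox{for all }j\geq 0.$$
Then $\rk(W;m^n)=\min(\dim W,\,nm(m+1)/2)$.
\end{thm}

\begin{proof}
Write $n=4k+s$ with $k=\lfloor35n/144\rfloor$, so that $n/36\le s<n/36+4$. We first show that $W$ is surjective for $\mm_-=((2m)^k,m^s)$ and injective for $\mm_+=((2m+1)^k,m^s)$. By Lemma \ref{moves}(a) it suffices to prove this for $T(9,h-R)$ and $T(9,h+R)$ respectively. Set
$$\begin{array}{lll}
A_1^-=k(2m+\frac34)^2,\quad&A_2^-=s(m+\frac34)^2,\quad&h_-=h-R-1,\\[4pt]
A_1^+=k(2m+\frac54)^2,&A_2^+=s(m+\frac14)^2,&h_+=h+R,
\end{array}$$
and $a_i^\pm=A_i^\pm/h_\pm^2$. For $n$ large,
$$\begin{array}{l}
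9h^2-A_1^--A_2^-=k(m-\frac9{16})-s(\frac m2+\frac9{16})\ge nm/20,\\[4pt]
A_1^++A_2^+-9h^2=k(m+\frac{25}{16})-s(\frac m2-\frac1{16})\ge nm/20.
\end{array}$$
Since $m\sqrt n/3\le h\le m\sqrt n/2$, for $c_0$ large this gives
$$a_1^-+a_2^-\le9\le a_1^++a_2^+.$$
Moreover, up to errors tending to $0$ as $c_0\to\infty$, uniformly in $m$, we have $8\le a_1^\pm\le11.6$ and $2.6\le1/a_2^\pm\le5.2$. So Proposition \ref{almost} applies to $T(a_1^\pm,h_\pm)$ with $k$ points and, after exchanging $x$ and $y$, to $T(a_2^\pm,h_\pm)$ with $s$ points.

The monomials of $T(9,h-R)$ are divided by a line into those of $T(a_1^-,h_-)$ and a set whose rows are at least as long as those of $T(a_2^-,h_-)$. The monomials of $T(9,h+R)$ are divided by a line into a subset of those of $T(a_1^+,h_+)$ and a set whose rows are at most as long as those of $T(a_2^+,h_+)$. Both assertions now follow from Lemma \ref{moves}(a) and (b).

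Fix $k+s$ general points, and let $U\subset W$ be the subspace with multiplicities at least $\mm_-$ there. Let $\phi_i:U\to B_{2m}$, for $1\le i\le k$, take the term of degree $2m$ at the $i$-th point. The function $\psi$ of Lemma \ref{rado} is submodular, and it depends only on $|I|$ because the points are general. So it is a concave function of $|I|$. It vanishes at $0$, and its value at $k$ is $\dim U$, by injectivity for $\mm_+$. Hence the minimum in Lemma \ref{rado} equals $\min(km,\dim U)$.

Thus $k$ general limit schemes $(\xi_i^2,\eta_i^2)^m$, together with $s$ points of multiplicity $m$, impose on $W$ all the conditions of $\mm_-$ and $\min(km,\dim U)$ more. This is maximal rank. Their union is a flat limit of $n$ points of multiplicity $m$, so we conclude by semicontinuity.
\end{proof}

\section{Two theorems}\label{two}

We return to $Z=mP_1+\cdots+mP_n\subset\PP$. Some hypotheses are needed for good postulation. It fails for $\cO_{\PP}\oplus\cO_{\PP}(1)$ whenever $l(Z)$ is not a triangular number, and it fails for $\Omega$ when $n=7$ and $m=9$ (\cite[Example 4.7]{GHI}).

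\begin{thm}\label{thmA}
There is an absolute constant $c$ with the following property. Let $V$ be a vector bundle of rank $r$ on $\PP$, and let $\sigma\ge\frac12$ be such that $H^1(V(k))=0$ whenever $\mu(V(k))\ge\sigma$. Let $n\ge c\sigma^2$ and $m\ge1$.
\begin{itemize}
\item[(a)] If $V$ is stable on some smooth cubic and $nm^2\ge c(r\sigma)^4$, then $Z$ postulates well with respect to $V$. In particular this holds for all $m$ once $n$ exceeds a bound depending only on $V$.
\item[(b)] If $V$ is semistable on some smooth cubic, then for all $k$
$$h^0(V(k)\otimes\cI_Z)\le\max\big(u(V),\ h^0(V(k))-r\,l(Z)\big),$$
where $u(V)$ is the largest $h^0$ of a twist of $V$ of slope less than $\sigma+3$.
\end{itemize}
\end{thm}

\begin{proof}
Stability and semistability are open conditions. So $V$ has the relevant property on the generic member of the pencil joining the given cubic to a nodal one. Taking $t$ as a parameter at the nodal member, we get a plane cubic $C$ over $\KK$ which is a Tate curve.

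A twist of $V$ of slope $\mu$ has at most $r(3\mu+1)$ independent sections on $C$, and none if $\mu<0$. Filtering by the order of vanishing along $C$, we find
$$h^0(V(k))\le r(\mu+4)^2/2\qquad\hbox{if }\mu=\mu(V(k))\ge0. \eqno(**)$$

Define $h$ by $9h^2=2l(Z)$, and consider first the twists with
$$3h-5\le\mu=\mu(V(k))\le3h+\sigma+4.$$
Write $V(k)=V_0(3J)$ with $\sigma\le\mu(V_0)<\sigma+3$. Then $J\ge h-(\sigma+8)/3$, so $J\ge\max(1,h/2)$ if $c$ is large. Put $\cE=V_0|_C$ and $\cN=\cO_C(3)$. By Lemma \ref{degen}(b), the rank of $\rho_k(V,Z)$ is at least $\rk(W;m^n)$, where $W=\gr_CH^0(V(k))$.

The row $W_l$ is the image of $H^0(V_0(3J-3l))$ in $H^0(\cE\otimes\cN^{J-l})$. It is the whole space for $l<J$, by the hypothesis on $H^1$, and it is zero for $l>\mu/3$. The rows with $l\ge J$ have total dimension
$$u=h^0(V_0)\le r(\sigma+7)^2/2.$$

In case (a) we have $J\ge m\sqrt n/6\ge r(u+1)$ if $c$ is large, so Proposition \ref{balance} applies to $W$. Since $\deg\cE/r<3\sigma+9$, part (iii) of that proposition shows that each $W^i$ satisfies the hypothesis of Theorem \ref{scalar} with $R=\sigma+3$. Therefore
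$$\rk(W;m^n)\ge\sum_i\min(\dim W^i,\,l(Z))=\min(\dim W,\ r\,l(Z)).$$
The last equality holds because the $\dim W^i$ differ by at most $1$.

In case (b), consider instead $W'=\bigoplus_{l<J}y^lW_l$. Filter $\cE$ with stable quotients of the same slope. These have no $H^1$ after twisting by $\cN^j$ with $j\ge1$. So $W'$ is filtered by the analogous spaces for the quotients, compatibly with restriction to fat points, and its rank is at least the sum of their ranks.

Apply Proposition \ref{balance}, with $u=0$, to each quotient. We get $r$ spaces of monomials in all, each of dimension $\lfloor\dim W'/r\rfloor$ or $\lceil\dim W'/r\rceil$. As before, $W'$ has maximal rank for $m^n$. Since $W'$ has codimension $h^0(V_0)\le u(V)$ in $W$, the inequality of (b) follows for these twists.

It remains to treat the twists outside our range. The lowest twist in the range has $\mu\le3h-4$, so by $(**)$ it has at most $r\,l(Z)$ sections. The kernel of $\rho_k(V,Z)$ there is zero in case (a), and has dimension at most $u(V)$ in case (b). The kernels for all lower twists embed in it. The highest twist in the range has $J\ge h$, so $\dim W'\ge9rJ^2/2\ge r\,l(Z)$ and $\rho_k(V,Z)$ is onto. Multiplying by a linear form not vanishing at any $P_i$ shows that it is onto for all higher twists.
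\end{proof}

For general bundles the number of points can be chosen independently of the bundle.

\begin{thm}\label{thmB}
There is an absolute constant $n_0$ with the following property. Let $n\ge n_0$ and $m\ge1$, and let $V$ be a general stable bundle of rank $r\ge2$ with first Chern class $c_1$ and discriminant $\Delta$. Then $Z$ postulates well with respect to $V$ in each of the following cases:
\begin{itemize}
\item[(a)] $\Delta\ge13$;
\item[(b)] $\gcd(r,3c_1)=1$ (as happens when $V$ is exceptional) and $nm^2\ge n_0r^4$.
\end{itemize}
\end{thm}

\begin{proof}
(a) Choose $\Delta'$ with $1<\Delta'\le\frac32$ such that $N=r(\Delta-\Delta')$ is an integer. Let $V'$ be a general stable bundle with invariants $r,c_1,\Delta'$; it exists by Remark \ref{facts}(i). It is semistable on a smooth cubic by Lemma \ref{restrict}. As $P(\frac12)=\frac{15}8>\Delta'$, Remark \ref{facts}(iii) shows that its twists of slope at least $\frac12$ have no higher cohomology. So Theorem \ref{thmA}(b) applies with $\sigma=\frac12$, and
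$$u(V')\le r\,(P(\tfrac72)-\Delta')\le r(13-\Delta')\le N.$$

Let $V''\subset V'$ be the kernel of a general surjection onto the structure sheaf of $N$ general points. Each of these $N$ linear conditions cuts down any given nonzero space of sections. Hence, for any given $k$,
$$h^0(V''(k)\otimes\cI_Z)\le\big(h^0(V'(k))-N-r\,l(Z)\big)_+.$$
The right side is $0$ for twists of slope less than $\frac12$, and it is $(\chi(V''(k))-r\,l(Z))_+$ for the others.

The sheaf $V''$ is slope-semistable and has the invariants of $V$. By Remark \ref{facts}(ii) and semicontinuity, the same bounds hold for $V$. Twists of $V$ of positive slope have $h^2=0$, hence $\chi\le h^0$, so $\rho_k(V,Z)$ has maximal rank. Finally, injectivity passes to lower twists and surjectivity to higher ones. So only two values of $k$ matter, and one general $V$ works for all $k$.

(b) By (a) we may assume $\Delta<13$. Since $P(4)=15$, Remark \ref{facts}(iii) lets us take $\sigma=4$. Now apply Lemma \ref{restrict} and Theorem \ref{thmA}(a).
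\end{proof}

On the Hilbert scheme of subschemes of $\PP$ of length $l(Z)$, let $H$ be the class of the divisor of schemes meeting a fixed line, and $B$ that of the divisor of nonreduced schemes. By \cite{Hu}, for $\mu>0$ no multiple of $\mu H-\frac12B$ is effective if $P(\mu)<l(Z)$. So the next statement is sharp up to the constant $13$.

\begin{cor}\label{hilb}
Let $n\ge n_0$ and $m\ge1$. If $\mu>0$ is rational and $P(\mu)\ge l(Z)+13$, then $Z$ does not lie in the stable base locus of $\mu H-\frac12B$.
\end{cor}

\begin{proof}
Choose $r\ge2$ with $r\mu\in\ZZ$, and let $V$ be a general stable bundle of rank $r$ and slope $\mu$ with $\chi(V)=r\,l(Z)$. Then $\Delta=P(\mu)-l(Z)\ge13$ and $h^0(V)=r\,l(Z)$. The determinant of $H^0(V)\to H^0(V|_Y)$, as $Y$ varies, is a section of a line bundle of class $r(\mu H-\frac12B)$ (\cite[Section 3]{ABCH}). By Theorem \ref{thmB}(a) it does not vanish at $Z$.
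\end{proof}

Finally we come back to the two bundles considered in \cite{GHI}.

\begin{cor}\label{urc}
After enlarging $n_0$, the SHGH Conjecture and the Uniform Resolution Conjecture hold for $Z=mP_1+\cdots+mP_n$, for all $n\ge n_0$ and all $m\ge1$.
\end{cor}

\begin{proof}
Both $\cO_{\PP}$ and $\Omega$ are stable on smooth cubics, the latter by Lemma \ref{restrict}. Both satisfy the hypothesis of Theorem \ref{thmA} with $\sigma=\frac12$. So $Z$ has the expected Hilbert function, and every $\rho_k(\Omega,Z)$ has maximal rank. By the Euler sequence (\cite[Lemma 3.1]{GHI}), the multiplication maps $I(Z)_k\otimes H^0(\cO_{\PP}(1))\to I(Z)_{k+1}$ then have maximal rank as well.
\end{proof}

\end{document}
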